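\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath}

\def\Spec{{\rm Spec}}
\def\Spa{{\rm Spa}}
\def\Aut{{\rm Aut}}
\def\an{{\rm an}}
\def\bfP{{\bf P}}
\def\bfQ{{\bf Q}}
\def\bfZ{{\bf Z}}
\def\calE{{\mathcal E}}
\def\calF{{\mathcal F}}
\def\calK{{\mathcal K}}
\def\calO{{\mathcal O}}
\def\calW{{\mathcal W}}
\def\calX{{\mathcal X}}
\def\calZ{{\mathcal Z}}
\def\gtn{{\mathfrak n}}
\def\oX{{\overline X}}
\def\oZ{{\overline Z}}
\def\veps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}

\newtheorem{theor}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[subsubsection]{Remark}

\begin{document}

\title{Compactification of wild Deligne--Mumford stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Nagata compactification, Deligne--Mumford stacks, wild ramification.}

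\begin{abstract}
We prove Nagata's compactification theorem for Deligne--Mumford stacks with no restriction on the stabilizers or on the residue characteristics. Any separated Deligne--Mumford stack of finite type over a quasi-compact and quasi-separated algebraic space, for example over $\bfZ$, is open in a proper Deligne--Mumford stack. We also show that ramification of a morphism, wild or not, can be removed by a Deligne--Mumford modification of the target. The main new ingredient is a family of tame polynomials, which allows one to confine wild ramification to a small neighborhood of a given valuation.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Nagata \cite{Nag}, a separated morphism of finite type between noetherian schemes is an open immersion followed by a proper morphism. Conrad, Lieblich and Olsson \cite{CLO} extended this to algebraic spaces, and noted that the case of Deligne--Mumford stacks ({\em DM stacks}) requires new ideas. Temkin and Tyomkin \cite{TT1,TT2} gave a valuative proof for algebraic spaces, following \cite{Tem}, with a view to a later extension to stacks.

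For stacks, Kresch \cite{Kre} treated quotient stacks with quasi-projective coarse space in characteristic zero. Rydh \cite{RyT} compactified all strictly tame morphisms, in particular all separated DM stacks of finite type in characteristic zero. His tool is {\em \'etalification}: tame ramification is removed by blow ups and root stacks. Wild \'etalification and wild compactification appear as goals in \cite{RyW}.

The difficulty is already visible for the weighted projective stack $\bfP(p,\dots,p)$ over $\bfZ[1/p]$. Its natural extension to $\bfZ$ has stabilizers $\mu_p$, so it is not a DM stack. Any DM compactification must have stabilizers of order divisible by $p$ in characteristic $p$, and root stacks are of no help there.

In this paper both problems are solved in all characteristics, including the mixed one. Theorem~\ref{nagatath} asserts that {\em any separated DM stack of finite type over a quasi-compact and quasi-separated algebraic space $S$ is a dense open substack of a DM stack proper over $S$}. The base may also be a DM stack with finite inertia. Theorem~\ref{etalificationth} asserts that {\em a separated, finitely presented $S$-space which is \'etale over a quasi-compact open $U\subseteq S$ becomes \'etale after a DM modification of $S$ and a finite modification of the source, both trivial over $U$}. As an application, any proper DM stack over $\bfQ$ has a proper flat DM model over $\bfZ$ (Corollary~\ref{modelcor}).

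Let us describe the method. A DM modification which is trivial over $U$ prescribes an open normal subgroup in the inertia group of each valuation at the boundary of $U$, and these subgroups vary in a locally constant way. We must make the subgroup at one given valuation as small as we wish (Theorem~\ref{uniformth}). The field extension to be absorbed spreads out only to a Zariski neighborhood, so it has to be cut off. For a monic polynomial $G$ and a radius $\veps$, consider the inertia elements that move all roots of $G$ by less than $\veps$. This subgroup is locally constant provided that no element moves a root by exactly $\veps$. If $\veps$ grows to $1$ away from the given valuation, the subgroup becomes the whole inertia group.

Only wild elements can move a root by exactly $\veps$. We exclude them by building $G$ from polynomials $h(s^q)+f(s)$. Here $h$ defines the given extension, $q$ is a large power of $p$, and $f$ runs through a family of tame polynomials whose norm is a power of $\veps$. The family comes from the observation that
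$$\int_0^s(\alpha_1\theta+\beta_1)^p(\alpha_2\theta+\beta_2)^{p^2}\cdots(\alpha_k\theta+\beta_k)^{p^k}d\theta$$
has $p$-integral coefficients.

The idea of reaching compactification through \'etalification is due to Rydh, and the use of semivaluations follows \cite{Tem,TT1,TT2}. Tame polynomials and the non-archimedean Rolle theorem were studied by Trucco \cite{Tru} and Faber \cite{Fab}. Perturbation by high $p$-th powers is a familiar device in characteristic $p$, see for example \cite{SY}. Ramification loci in spaces of valuations are studied in \cite{Hueb,HT}, and the openness in Proposition~\ref{inertiaprop} is a result of the same kind.

\subsection{The structure of the paper}
Section~\ref{prelimsec} lists the results we quote, introduces boundary points and models, and proves a valuative criterion for a morphism to become \'etale after a blow up. In Section~\ref{polysec}, which is elementary, we construct the tame polynomials. They are used in Section~\ref{uniformsec} to construct uniform coverings, the valuative counterpart of DM modifications. Section~\ref{mainsec} deduces the main theorems.

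\section{Preliminaries}\label{prelimsec}

\subsection{Algebraic spaces and stacks}
All algebraic spaces and stacks are quasi-compact and quasi-separated. Quasi-finite morphisms are of finite type.

\subsubsection{Coarse spaces}\label{coarsesec}
Let $X$ be a DM stack with finite inertia and of finite type over a noetherian algebraic space $S$. Then $X$ has a coarse space $U$ of finite type over $S$, whose formation commutes with flat base change. The morphism $X\to U$ is proper and quasi-finite, and $U$ is $S$-separated if $X$ is so; see \cite{KM} and \cite[Theorem~6.12]{RyQ}. There exist an \'etale surjection $U_1\to U$ and a finite \'etale surjection $W\to X\times_UU_1$ with $U_1$ and $W$ affine, see \cite[Lemma~2.2.3]{AV}.

\subsubsection{Compactifications and blow ups}\label{blowsec}
We use the following three theorems.

(i) A separated morphism of finite type between algebraic spaces is a dense open immersion followed by a proper morphism \cite[Theorem~1.2.1]{CLO}.

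(ii) Let $Y\to P$ be a morphism of finite type between noetherian algebraic spaces, quasi-finite over an open $U\subseteq P$. Then the strict transform of $Y$ under a suitable $U$-admissible blow up $P'\to P$ is quasi-finite over $P'$ \cite[I, Corollaire~5.7.10]{RG}.

(iii) A representable, separated, quasi-finite morphism of noetherian DM stacks with separated diagonals is an open immersion followed by a finite morphism \cite[Th\'eor\`eme~16.5]{LMB}. In particular, a finite morphism to an open subspace of a noetherian algebraic space $Y$ extends to a finite morphism to $Y$.

\subsubsection{Approximation}\label{approxsec}
Let $X\to S$ be a morphism of DM stacks. By \cite[Theorems C and D]{RyA}, $X$ is a filtered limit of finitely presented DM stacks $X_\lambda$ over $S$ with affine transition morphisms. If $X\to S$ is separated, or has finite inertia, then the same can be arranged for $X_\lambda\to S$. If $X\to S$ is of finite type, then $X\to X_\lambda$ can be taken to be closed immersions. Finitely presented stacks and morphisms over such a limit descend to a finite level, together with their standard properties \cite[Appendix~B]{RyA}.

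\subsection{Boundary points}
Until the end of Section~\ref{uniformsec}, $P$ is a noetherian algebraic space, $D\subset P$ is an effective Cartier divisor, and $U=P\setminus D$. A local equation of $D$ is denoted by $t$.

\subsubsection{The definition}
A {\em boundary point} is a triple $x=(\Omega,O,\phi)$, where $O$ is a non-trivial valuation ring of an algebraically closed field $\Omega$ and $\phi\colon\Spec(O)\to P$ is a morphism. We require that $\phi^{-1}(U)$ is the generic point, and that $\Omega$ is algebraic over the residue field $K$ of its image in $U$. These are geometric versions of the adic semivaluations of \cite{TT1}.

Valuations are written multiplicatively and may have any rank. We call $a\in\Omega$ {\em topologically nilpotent} if $a^n\in tO$ for some $n$. Since $O[1/t]=\Omega$, such elements form the maximal ideal of a valuation ring of rank one containing $O$.

\subsubsection{Inertia}
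The {\em inertia group} $I_x$ consists of the automorphisms of $\Omega$ that preserve $O$ and $\phi$ and act trivially on the residue field of $O$. It is a closed subgroup of the profinite group $\Aut(\Omega/K)$, and it preserves absolute values. If $W\to U$ is separated and quasi-finite, then $I_x$ acts continuously on the finite set $W(x)$ of $U$-morphisms $\Spec(\Omega)\to W$.

Let $W^\an$ be the set of isomorphism classes of pairs $(x,w)$ with $w\in W(x)$. A subset $\calW\subseteq W^\an$ determines $I_x$-stable subsets $\calW(x)\subseteq W(x)$.

\subsubsection{Topology}
Fix an \'etale presentation $V=\Spec(B)\to P$ on which $D$ is principal. The set $(W\times_PV)^\an$, formed over the base $V$, underlies the analytic adic space obtained from the scheme $W\times_PV$ by base change to $\Spa(B[1/t],B)$. Here $B$ carries the $t$-adic topology. This space is locally spectral and quasi-separated. It has a basis of quasi-compact opens $\Spa(C[1/t],C)$, where $C$ is a finitely generated $B$-algebra and $\Spec(C[1/t])$ is open in $W\times_PV$. Its specializations are obtained by shrinking the valuation ring; see \cite[\S\S1.1--1.2]{Hub}.

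We give $W^\an$ the quotient topology. A subset of $W^\an$ is {\em bounded} if it lies in a quasi-compact open, and {\em pro-constructible} if its preimage in $(W\times_PV)^\an$ is so.

\subsubsection{Some facts}\label{factsec}
An \'etale morphism of adic spaces is open \cite[Proposition~1.7.8]{Hub}. Applying this to the projections $V\times_PV\to V$, we see that the quotient map is open and that quasi-compact opens have quasi-compact preimages. Hence the following facts can be checked over $V$.

(i) {\em The space $U^\an$ is quasi-compact. If $W'\to W$ is \'etale then $W'^\an\to W^\an$ is open.}

(ii) {\em The closure of a quasi-compact open consists of specializations of its points, and it is bounded.} Indeed, $|a|\le 1$ at a point implies $|ta|\le 1$ at its specializations.

(iii) {\em A filtered intersection of non-empty bounded pro-constructible sets is non-empty. Images of such sets under maps $W'^\an\to W^\an$ are pro-constructible.} This is the compactness of the constructible topology.

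(iv) {\em The image in $U^\an$ of a bounded closed subset of $W^\an$ is closed.} Indeed, the image is pro-constructible, and specializations lift to $W^\an$.

\subsection{Models}

\subsubsection{The definition}
A {\em model} is a separated $P$-space $Y$ of finite type such that $Y_U\to U$ is quasi-finite. Let $Y\la x\ra\subseteq Y_U(x)$ be the set of $P$-morphisms $\Spec(O)\to Y$. These sets define a quasi-compact open $\la Y\ra\subseteq Y_U^\an$. To see this, pass to an affine \'etale presentation of $Y\times_PV$ and use that $O$ is strictly henselian.

A morphism of models $Y_1\to Y$ {\em preserves inertia} at $y_1\in Y_1\la x\ra$ if $y_1$ and its image have the same stabilizer in $I_x$.

\subsubsection{Existence of models}\label{enoughsec}
Let $\calW\subseteq W^\an$ be open and $w\in\calW$. By the definition of the topology, there is an affine model $Y\to V$, with $Y_U$ open in $W\times_PV$, such that the image of $\la Y\ra$ contains $w$ and lies in $\calW$. The map $\la Y\ra\to\calW$ preserves stabilizers. Indeed, a lifting of $\phi$ to $V$ is determined by its restriction to the closed point, so it is fixed by $I_x$.

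\subsubsection{Centers}\label{centersec}
Let $Z$ be a $P$-space such that $Z_U$ is dense in $Z$ and quasi-finite over $U$. Then any point of $Z$ over $D$ is the center of a $P$-morphism $\Spec(O)\to Z$ for some boundary point. To find one, pass to an affine \'etale neighborhood and choose a valuation ring with this center and with generic point in $Z_U$. Divide it by $\bigcap_n(t^n)$, restrict the result to the residue field of the image of its generic point, and extend to an algebraic closure.

\subsubsection{$U$-normal spaces}\label{normalsec}
A $P$-space $Z$ is {\em $U$-normal} if $\calO_Z$ is an integrally closed subsheaf of the direct image of $\calO_{Z_U}$. This property passes to \'etale $Z$-spaces. On a $U$-normal $Z$, any idempotent over $U$ extends to $Z$. So does any section over $U$ of an integral morphism to $Z$.

Given a model $Y$ and a $U$-admissible blow up $P'\to P$, let $Y'$ denote the integral closure of $Y\times_PP'$ in $Y_U$. It is $U$-normal, $Y'_U=Y_U$, and elements of $Y\la x\ra$ lift to $Y'$ uniquely. The space $Y'$ need not be of finite type over $P$.

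\subsubsection{Potentially \'etale morphisms}
A morphism of models $Z\to Y$ is {\em potentially \'etale} if $Z'\to Y'$ is \'etale for some $P'$. The same then holds for any blow up $P''$ dominating $P'$, because $Z'\times_{Y'}Y''$ is $U$-normal and so equals $Z''$. In particular, potentially \'etale morphisms are closed under composition.

\begin{lem}\label{potlem}
Let $Z\to Y$ be a morphism of models.

(i) If it is \'etale, or if $Z_U\to Y_U$ is an open immersion, then it is potentially \'etale.

(ii) If it is potentially \'etale then it preserves inertia at all points.
\end{lem}
\begin{proof}
(i) In the \'etale case $Z'=Z\times_YY'$. In the second case, choose $P'$ so that the strict transform of $Z$ is quasi-finite over $P'$. Then the schematic closure $Z^*$ of $Z_U$ in $Z\times_YY'$ is separated and quasi-finite over $Y'$. \'Etale-locally on $Y'$, any point of $Z^*$ has an open neighborhood which is finite over $Y'$. Over $U$ this neighborhood is open and closed in $Y'$, so by $U$-normality it is open and closed in $Y'$. Thus $Z^*\to Y'$ is \'etale. It follows that $Z^*$ is $U$-normal, and hence $Z^*=Z'$.

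(ii) Let $z\in Z\la x\ra$, and let $\sigma\in I_x$ fix its image. Then $z$ and $\sigma z$ give two liftings to $Z'$ of one morphism $\Spec(O)\to Y'$. They agree on the closed point, hence they coincide.
\end{proof}

\subsubsection{A valuative criterion}
We now prove the converse of Lemma~\ref{potlem}(ii).

\begin{lem}\label{sectionlem}
Let $Y_1\to Y$ be a morphism of models which is \'etale over $U$ and preserves inertia at $y_1\in Y_1\la x\ra$. Then there is a morphism of models $Z\to Y_1$ such that $Z\to Y$ is potentially \'etale and $y_1$ lifts to $Z\la x\ra$.
\end{lem}
\begin{proof}
Let $y$ be the image of $y_1$. It suffices to find a potentially \'etale $Z\to Y$, a lifting $z$ of $y$, and a $Y$-morphism $Z_U\to Y_1$ taking $z$ to $y_1$. Indeed, by Lemma~\ref{potlem}(i) we can then replace $Z$ by the closure of the graph in $Z\times_YY_1$.

We may make potentially \'etale base changes to which $y$ lifts. So assume that $Y=\Spec(C)$ and that $t\in C$, and set $A=C[1/t]$. We may adjoin to $C$ any $a\in A$ with $|a(y)|\le1$. We may also invert in $A$ any $c$ with $c(y)\ne0$, by adjoining $t^N/c$ to $C$ for large $N$.

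Thus we can assume that $y_1$ lies in an open subscheme $\Spec((A[T]/g)[1/b])$ of $Y_{1,U}$ on which $g'$ is invertible. Let $k(y)\subseteq\Omega$ be the field generated by the image of $A$. The element $T(y_1)$ is separable over $k(y)$. It is fixed by the stabilizer of $y$, which is the usual inertia group of $\Omega/k(y)$. Hence it lies in the fraction field of the strict henselization of $O\cap k(y)$. So $T(y_1)\in k(y)(\theta)$, where $\theta$ is a root of a monic polynomial $g_1$ over $O\cap k(y)$ and $|g_1'(\theta)|=1$. We lift $g_1$ to $C$ and pass to the standard \'etale $C$-algebra it defines. After inverting one more element we have $T(y_1)=a(y)$ for some $a\in A$ with $g'(a)$ invertible.

Now write
$$\frac{g(a+t^NS)}{t^Ng'(a)}=c_0+S+\sum_{j\ge2}c_jS^j .$$
Then $c_0(y)=0$, and $|c_j(y)|\le1$ for all $j$ if $N$ is large. So we may assume that all $c_j$ lie in $C$. Let $Z$ be the \'etale locus of the $C$-scheme defined by this polynomial, and let $z$ be given by $S=0$. After inverting $b(a+t^NS)$, the substitution $T=a+t^NS$ is the required morphism.
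\end{proof}

\begin{prop}\label{inertiaprop}
Let $f\colon Y_1\to Y$ be a morphism of models which is \'etale over $U$. Then the set of points at which $f$ preserves inertia is open in $\la Y_1\ra$. If it is all of $\la Y_1\ra$ then $f$ is potentially \'etale.
\end{prop}
\begin{proof}
Let $Z$ be as in Lemma~\ref{sectionlem}. The image of $\la Z\ra$ in $\la Y_1\ra$ is open by \S\ref{factsec}(i), and $f$ preserves inertia on it by Lemma~\ref{potlem}(ii). This proves the first claim.

For the second, take a finite disjoint union of such models, so that $\la Z\ra\to\la Y_1\ra$ is surjective. Choose $P'$ with $Z'\to Y'$ \'etale. The graph of $Z'\to Y'_1$ is a closed subspace of the $U$-normal space $Z'\times_{Y'}Y'_1$. It is the schematic closure of its part over $U$, and that part is open and closed. Hence the graph is open, and $Z'\to Y'_1$ is \'etale. So $Y'_1\to Y'$ is \'etale along the image of $Z'$. By \S\ref{centersec}, this image contains all points over $D$.
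\end{proof}

\section{Tame polynomials}\label{polysec}
In this section $p$ is a prime and $\Omega$ is an algebraically closed valued field of residue characteristic $p$. For a tuple $z$ or a polynomial $f$, we write $\|z\|$ and $\|f\|$ for the largest absolute value of an entry or a coefficient.

\subsection{A $p$-integral primitive}

\subsubsection{Wild automorphisms}\label{wildsec}
An automorphism $\sigma$ of $\Omega$ is {\em wild} if it preserves absolute values, acts trivially on the residue field, and all its orbits have $p$-power length. In this case
\begin{equation}\label{wildeq}
|\sigma a-a|<|a|\quad\text{for all }a\in\Omega^\times.
\end{equation}
Indeed, the product of the elements $\sigma^i(\sigma a/a)$ over a period of $a$ equals $1$. So the residue of $\sigma a/a$ is a $p$-power root of unity, and hence equals $1$.

\subsubsection{The primitive}
For $k\ge0$ set $d_k=1+p+\dots+p^k$ and
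$$F_k(s;\alpha,\beta)=\int_0^s\prod_{i=1}^k(\alpha_i\theta+\beta_i)^{p^i}d\theta .$$
This polynomial has degree $d_k$ in $s$. It is homogeneous of degree $p^i$ in $(\alpha_i,\beta_i)$.

\begin{lem}\label{integrallem}
The coefficients of $F_k$ lie in $\bfZ_{(p)}$.
\end{lem}
\begin{proof}
We have $F_0=s$. Set $l=\alpha_ks+\beta_k$. Integration by parts gives
$$F_k=F_{k-1}l^{p^k}-p^k\alpha_k\int_0^sF_{k-1}l^{p^k-1}.$$
The last integration introduces only denominators $j\le d_k<p^{k+1}$, and for these $p^k/j\in\bfZ_{(p)}$. The lemma follows by induction.
\end{proof}

So $F_k$ can be evaluated in $\Omega$, whatever the characteristic of $\Omega$ is. The next lemma is a form of Rolle's theorem.

\begin{lem}\label{rollelem}
Let $\alpha,\beta\in\Omega^k$ and $f=F_k(s;\alpha,\beta)\in\Omega[s]$.

(i) We have $\|f\|=\prod_i\max(|\alpha_i|,|\beta_i|)^{p^i}$.

(ii) Assume that $f\ne0$ and that a wild automorphism $\sigma$ fixes all points $(\alpha_i:\beta_i)\in\bfP^1(\Omega)$. If $s\in\Omega$ and $\sigma s\ne s$ then $f(\sigma s)\ne f(s)$. If moreover $|s|\le1$ then
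$$|f(\sigma s)-f(s)|\ge\|f\|\cdot|\sigma s-s|^{d_k}.$$
\end{lem}
\begin{proof}
(i) The product bounds $\|f\|$ from above by Lemma~\ref{integrallem} and homogeneity. It equals $\|f'\|$ by Gauss's lemma, and $\|f'\|\le\|f\|$.

(ii) Set $\eta=\sigma s-s$ and $b_i=\alpha_is+\beta_i$. Then $|\alpha_i\eta|<|b_i|$. This is clear if $\alpha_i=0$, and otherwise it is (\ref{wildeq}) for $a=s+\beta_i/\alpha_i$. Put $\xi_i=\alpha_i\eta/b_i$. Then
$$f(s+\eta)-f(s)=F_k(\eta;\alpha,b)=\eta\cdot\prod_ib_i^{p^i}\cdot F_k(1;\xi,1).$$
These identities hold universally over $\bfQ$, hence over $\bfZ_{(p)}$. The last factor is a polynomial in $\xi$ over $\bfZ_{(p)}$ with constant term $1$, so it has absolute value $1$. Thus $|f(\sigma s)-f(s)|=|\eta|\prod_i|b_i|^{p^i}\ne0$.

Assume that $|s|\le1$. If $|\beta_i|>|\alpha_i|$ then $|b_i|=|\beta_i|$, and in any case $|b_i|>|\alpha_i\eta|$. So $|b_i|\ge|\eta|\max(|\alpha_i|,|\beta_i|)$, and the inequality follows from (i).
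\end{proof}

\subsection{Families}

\subsubsection{Tame polynomials of prescribed norm}
The linear family $\sum z_is^i$ has norm $\|z\|$, but in general its members do not satisfy Rolle's theorem. We replace it by a finitely-valued family.

\begin{prop}\label{familyprop}
For any $M\ge1$ there exist integers $n,d\ge1$ with the following property. To any $\Omega$ and $z\in\Omega^M$ one can assign a non-empty finite multiset $\calF(z)\subset s\Omega[s]$ of polynomials of degree at most $d$, so that:

(i) If $\Phi$ is a polynomial over $\bfZ_{(p)}$ in the coefficients of $f$ and in some auxiliary variables, then $\prod_{f\in\calF(z)}\Phi(f)$ is given by a polynomial over $\bfZ_{(p)}$ in $z$ and the auxiliary variables, independent of $\Omega$.

(ii) We have $\|f\|=\|z\|^n$ for all $f\in\calF(z)$.

(iii) Let $z\ne0$, let $f\in\calF(z)$, and let $\sigma$ be a wild automorphism fixing $z$. Then $\sigma$ fixes $f$. If $\sigma s\ne s$ then $f(\sigma s)\ne f(s)$, and if moreover $|s|\le1$ then $|f(\sigma s)-f(s)|\ge\|z\|^n|\sigma s-s|^d$.
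\end{prop}
\begin{proof}
For $M=1$ take $\calF(z)=\{z_1s\}$ and $n=d=1$. Assume that $\calF$, $n$ and $d$ are constructed for $M$, and let $z=(z',z_{M+1})$. For $f\in\calF(z')$ set $g=f+z_{M+1}^n$. Since $f$ has no constant term, $\|g\|=\|z\|^n$. Factor
$$g=\prod_{i=1}^d(a_is+b_i),$$
where some $a_i$ may vanish. For a permutation $\pi$ of $\{1,\dots,d\}$ set
$$g_\pi=F_d(s;\alpha,\beta),\qquad\alpha_i=a_{\pi(i)}^{p^{d-i}},\quad\beta_i=b_{\pi(i)}^{p^{d-i}} .$$
The polynomial $g_\pi$ is homogeneous of the same degree $p^d$ in each pair $(a_i,b_i)$. Hence it does not change when the pairs are multiplied by scalars with product $1$, and the multiset $\{g_\pi\}_\pi$ depends only on $g$. Let $\calF(z)$ consist of the $g_\pi$ for all $f$ and $\pi$. We claim that it works with the integers $np^d$ and $1+p+\dots+p^d$.

(i) The product $\prod_\pi\Phi(g_\pi)$ is symmetric in the pairs $(a_i,b_i)$, and each of its monomials has equal degrees in all pairs. By the theorem on symmetric polynomials, it is a polynomial over $\bfZ_{(p)}$ in the coefficients of $g$ and the auxiliary variables. Now apply the induction hypothesis, with $z_{M+1}$ as one more auxiliary variable.

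(ii) By Lemma~\ref{rollelem}(i) and Gauss's lemma, $\|g_\pi\|=\|g\|^{p^d}$.

(iii) If $z'=0$ then $g$ is a non-zero constant fixed by $\sigma$. If $z'\ne0$ then $\sigma$ fixes $f$ and $g$ by induction. A root $s$ of $g$ then satisfies $f(\sigma s)=f(s)$, and so $\sigma s=s$. In both cases $\sigma$ fixes $g\ne0$ and all points $(a_i:b_i)$. Thus it multiplies the pairs $(a_i,b_i)$ by scalars with product $1$, and so it fixes each $g_\pi$. The remaining claims follow from Lemma~\ref{rollelem}(ii).
\end{proof}

\subsubsection{Polynomials with a gap}
We now add to $f$ a polynomial which is almost constant on discs of radius $\|z\|$.

\begin{cor}\label{gapcor}
Let $M,n,d$ be as above, let $r\ge1$, and set $k=r(n+d+1)$ and $q=p^k$. Let $z\in\Omega^M$ be such that $\veps:=\|z\|$ satisfies $0<\veps\le1$ and $|p|^r\le\veps$. For a non-constant monic $h\in\Omega[s]$ with $\|h\|=1$ set
$$G(s)=\prod_{f\in\calF(z)}\bigl(h(s^q)+f(s)\bigr).$$
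Then $G$ is monic, and any root $s$ of $G$ has the following properties:

(i) $|s|\le1$ and $|h(s^q)|\le\veps$;

(ii) $|\sigma s-s|\ne\veps$ for any wild automorphism $\sigma$ fixing $z$ and $h$.
\end{cor}
\begin{proof}
Since $q>d$, the factors of $G$ are monic with integral coefficients. So $|s|\le1$. For some $f\in\calF(z)$ we have $h(s^q)=-f(s)$, and this gives (i).

Assume that $\eta=\sigma s-s$ has absolute value $\veps$. Then $\veps<1$ by (\ref{wildeq}). In the valuation ring of $\Omega$ we have $(s+\eta)^q\equiv s^q$ modulo $(p,\eta)^{k+1}$, and $(p,\eta)^r\subseteq(\eta)$. Therefore
$$|h(\sigma s^q)-h(s^q)|\le\veps^{n+d+1}.$$
Since $\sigma$ fixes $h$ and $f$, the left side equals $|f(\sigma s)-f(s)|$. By Proposition~\ref{familyprop}(iii) this is at least $\veps^{n+d}$, a contradiction.
\end{proof}

\section{Uniform coverings}\label{uniformsec}
Throughout this section we assume that
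\begin{equation}\label{chareq}
\text{either $P$ is a $\bfQ$-space, or some positive integer vanishes on $D$.}
\end{equation}
In the second case, at each boundary point some prime $p$ is topologically nilpotent.

\subsection{Definitions and formulations of main results}

\subsubsection{Uniform coverings}
A {\em uniform covering} is a model $E$, \'etale over $U$, such that for each boundary point $x$ the set $E\la x\ra$ is non-empty and all its elements have the same stabilizer $N_x(E)\subseteq I_x$. The product of two uniform coverings is a uniform covering, and $N_x(E_1\times_PE_2)=N_x(E_1)\cap N_x(E_2)$.

\begin{theor}\label{uniformth}
For any boundary point $x$ and any open subgroup $H\subseteq I_x$ there exists a uniform covering $E$ with $N_x(E)\subseteq H$.
\end{theor}

The theorem is proved in \S\ref{uniformproofsec}. We will use it through the following consequence.

\begin{cor}\label{killcor}
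Let $Y_1\to Y$ be a morphism of models which is \'etale over $U$. Then there is a uniform covering $E$ such that $Y_1\times_PE\to Y\times_PE$ preserves inertia at all points.
\end{cor}
\begin{proof}
For a uniform covering $E$, let $B_E\subseteq U^\an$ be the image of the set of points of $\la Y_1\times_PE\ra$ at which inertia is not preserved. It is pro-constructible by Proposition~\ref{inertiaprop} and \S\ref{factsec}(iii). Also $B_{E_1\times_PE_2}\subseteq B_{E_1}\cap B_{E_2}$. If $N_x(E)$ acts trivially on the finite set $Y_1\la x\ra$ then $x\notin B_E$. So the intersection of all $B_E$ is empty by Theorem~\ref{uniformth}, and hence some $B_E$ is empty.
\end{proof}

\subsection{Proofs}\label{uniformproofsec}

\subsubsection{Localization}
Fix $x$, and let $K$ be the residue field of its image in $U$. By \cite[Ch.~II, Theorem~6.4]{Knu}, the monomorphism $\Spec(K)\to U$ factors through an \'etale morphism $W=\Spec(A)\to U$. We obtain a point $w_0\in W$ with residue field $K$ and an element $w_x\in W(x)$ over it.

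Let $\gtn\subset\calO_{W,w_0}$ be the set of germs whose value at $w_x$ is topologically nilpotent. After shrinking $W$ we can choose a unit $\tau\in A$ which lies in $\gtn$. The next lemma finds a region of $W^\an$ from which a construction can be extended trivially to the whole of $U^\an$.

\begin{lem}\label{locallem}
Let finitely many elements of $\gtn$ be given. Then there exist an affine open $W_0\subseteq W$ containing $w_0$, a finite tuple $z$ of functions on $W_0$, and an open $\calW\subseteq W_0^\an$ containing $w_x$, such that:

(i) the entries of $z$ lie in $\gtn$ and include $\tau$ and the given elements;

(ii) $\|z\|\le1$ and $|\tau|<1$ on $\calW$;

(iii) for any boundary point $x'$, the set $\calW(x')$ has at most one element;

(iv) the image of $\{w\in\calW:\|z(w)\|<1\}$ in $U^\an$ is closed.
\end{lem}
\begin{proof}
Let $\Sigma\subset W^\an$ be the set of points over $w_0$ that induce on $K$ the same valuation of rank one as $w_x$. Its preimage in $(W\times_PV)^\an$ is the closure of a finite set, so $\Sigma$ is quasi-compact. The locus where $\tau$ is topologically nilpotent is the union of the open sets $|\tau|^N\le|t|$. Choose a quasi-compact open $\calW_1\supseteq\Sigma$ inside this locus, and let $\calK$ be its closure. By \S\ref{factsec}(ii), $\calK$ is bounded and $\tau$ is topologically nilpotent on $\calK$.

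Consider the tuples $z=(a_i/b)$ with $a_i,b\in A$ and $b(w_0)\ne0$ that satisfy (i) and have an entry of the form $\tau^N/b$. For such a tuple set
$$\calK_z=\{w\in\calK:\ |a_i(w)|\le|b(w)|\text{ for all }i\}.$$
Since $\tau$ is a unit, $b$ does not vanish on $\calK_z$, and $\calK_z$ is open and constructible in $\calK$. The sets $\calK_z$ contain $w_x$ and form a filtered family.

We claim that any point $w$ of their intersection lies in $\Sigma$. Indeed, $w$ factors through $\Spec(\calO_{W,w_0})$, and $|a(w)|\le1$ for all $a\in\gtn$. If $a\in\gtn$ then $a^N/\tau\in\gtn$ for large $N$, so $a(w)$ is topologically nilpotent. If $a$ vanishes at $w_0$ then $a/\tau^N\in\gtn$ for all $N$, so $a(w)=0$. Thus $w$ lies over $w_0$, and the elements of $K$ that are topologically nilpotent at $w_x$ are so at $w$. This forces the two valuations of rank one to be equivalent, and proves the claim.

By \S\ref{factsec}(iii), applied to the sets $\calK_z\setminus\calW_1$, we have $\calK_z\subseteq\calW_1$ for large $z$. Next, two points of $\Sigma(x')$ coincide, because $\Spec(K)\to U$ is a monomorphism. Apply \S\ref{factsec}(iii) in $(W\times_UW\setminus\Delta)^\an$ to the sets of pairs of distinct points of $\calK_z$. We obtain that $\calK_z$ satisfies (iii) for large $z$.

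For $z$ with both properties, set $W_0=\Spec(A[1/b])$ and $\calW=\calK_z$. This set is open, because it is open in $\calK$ and lies in $\calW_1$. Conditions (i)--(iii) hold. The set in (iv) is obtained from $\calK$ by removing the open sets $|b|\le|a_i|\ne0$. So it is bounded and closed, and (iv) follows from \S\ref{factsec}(iv).
\end{proof}

\subsubsection{The polynomial $G$}\label{Gsec}
We now prove Theorem~\ref{uniformth}. Choose a finite Galois extension $L/K$ in $\Omega$ such that the elements of $I_x$ acting trivially on $L$ lie in $H$. Let $h$ be the minimal polynomial of a primitive element, and let $m=\deg h$. Multiplying the primitive element by a power of $\tau$, we may assume that all roots of $h$ are topologically nilpotent. Choose $\delta\in|\Omega^\times|$ with $\delta\le1$ such that distinct roots of $h$ are at distance at least $\delta$.

Lift the non-leading coefficients of $h$ to $\gtn$ and apply Lemma~\ref{locallem} to them. In the second case of (\ref{chareq}), let $p$ be the prime lying in $\gtn$, and add to the given elements $p$ and some $p^N/\tau\in\gtn$. Then all points of $\calW$ have residue characteristic $p$. The lifted polynomial, still denoted by $h$, satisfies $\|h\|=1$ on $\calW$.

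Replace all entries of $z$ by their $r$-th powers. This does not affect (ii)--(iv) of the lemma. Set $\veps(w)=\|z(w)\|$, and choose $r$ so large that
\begin{equation}\label{smalleq}
\veps(w_x)<\delta^m .
\end{equation}
On $\calW$ we have $0<\veps\le1$, and in the second case also $|p|^r\le\veps$.

In the first case of (\ref{chareq}), set $q=1$ and $G=h$. In the second case, define $q$ and $G$ as in Corollary~\ref{gapcor}. By Proposition~\ref{familyprop}(i), $G$ is a monic polynomial over $W_0$ once we invert on $W_0$ an integer prime to $p$. This does not change $\calW$. We write $G_w$ for the value of $G$ at $w\in\calW$.

\subsubsection{The gap}\label{gapsec}
Let $w\in\calW(x')$. It is fixed by $I_{x'}$ by Lemma~\ref{locallem}(iii), so $I_{x'}$ permutes the roots of $G_w$. We claim that
\begin{equation}\label{gapeq}
|\sigma s-s|\ne\veps(w)\quad\text{for all $\sigma\in I_{x'}$ and all roots $s$ of $G_w$.}
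\end{equation}
Assume the contrary. Choose an entry $c$ of $z(w)$ with $|c|=\veps(w)$, and set $a=(\sigma s-s)/c$. Then $|a|=1$. Since $\sigma$ fixes $c$ and acts trivially on the residue field, $(\sigma^is-s)/c$ has the same residue as $ia$. So the length of the orbit of $s$ vanishes in the residue field. This is impossible in the first case of (\ref{chareq}).

In the second case, let $\sigma_p$ be the pro-$p$ component of $\sigma$ in the profinite group $I_{x'}$. It acts on $s$ as $\sigma^i$ for some $i\equiv1\pmod p$. Thus $\sigma_p$ is wild and $|\sigma_ps-s|=\veps(w)$, contrary to Corollary~\ref{gapcor}(ii).

\subsubsection{The subgroups $N_{x'}$}
If $\calW(x')=\{w\}$, set
$$N_{x'}=\{\sigma\in I_{x'}:\ |\sigma s-s|<\veps(w)\text{ for all roots $s$ of $G_w$}\}.$$
If $\calW(x')$ is empty, set $N_{x'}=I_{x'}$. The roots of $G_w$ are integral, so $N_{x'}=I_{x'}$ also when $\veps(w)=1$.

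The inclusion $N_x\subseteq H$ is proved as in Krasner's lemma. Let $s$ be a root of $G_{w_x}$. Then $|h(s^q)|<\delta^m$ by Corollary~\ref{gapcor}(i) and (\ref{smalleq}); in the first case this is trivial. So $|s^q-\theta|<\delta$ for some root $\theta$ of $h$. If $\sigma\in N_x$ then $|\sigma s^q-s^q|<\delta$, and hence $|\sigma\theta-\theta|<\delta$. Thus $\sigma\theta=\theta$, and $\sigma$ acts trivially on $L=K(\theta)$.

\subsubsection{The covering}
It remains to find a uniform covering $E$ with $N_{x'}(E)=N_{x'}$ for all $x'$. By \S\ref{enoughsec} and \S\ref{factsec}(i), it suffices to prove the following local claim, and then take a finite disjoint union of models.

{\em For each $x'$ there are a separated \'etale $Q\to U$ and an open $\calE\subseteq Q^\an$ such that $\calE(x')\ne\emptyset$ and, for every $x''$, all elements of $\calE(x'')$ have stabilizer $N_{x''}$.}

If $\calW(x')=\emptyset$, take $Q=U$ and let $\calE$ be the complement of the closed set in Lemma~\ref{locallem}(iv).

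Assume that $\calW(x')=\{w\}$. Split the roots of $G_w$ into classes of the equivalence relation $|s-s'|<\veps(w)$. This factors $G_w$ into pairwise coprime monic polynomials. Let $Q$ be the $W_0$-scheme of factorizations $G=G_1\cdots G_l$ into monic factors of the same degrees with invertible pairwise resultants. It is affine and \'etale over $W_0$. Let $\calE$ be the set of points of $Q^\an$ over $\calW$ at which

(a) $|s-s'|\le\veps$ whenever $s$ and $s'$ are roots of the same $G_i$, and

(b) $|s-s'|\ge\veps$ whenever $s$ and $s'$ are roots of different factors.

Our factorization of $G_w$ lies in $\calE(x')$. The set $\calE$ is open. Indeed, locally $\veps=|c|$ for an entry $c$ of $z$. Then (a) and (b) say that the monic polynomials with roots $(s-s')/c$, respectively $c/(s-s')$, have integral coefficients. These coefficients are regular functions on $Q[1/c]$.

Finally, let $e\in\calE(x'')$ and $\sigma\in I_{x''}$. Then $\sigma$ fixes $e$ if and only if it preserves the set of roots of each $G_i$. If it does, then it moves each root by at most $\veps$ by (a), and so $\sigma\in N_{x''}$ by (\ref{gapeq}). Conversely, an element of $N_{x''}$ preserves these sets by (b). This proves the claim, and with it Theorem~\ref{uniformth}.\qed

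\section{Compactification and \'etalification}\label{mainsec}

\subsection{Formulations of main results}

\subsubsection{Compactification}
Recall that all spaces and stacks are quasi-compact and quasi-separated.

\begin{theor}\label{nagatath}
Let $S$ be an algebraic space or, more generally, a DM stack with finite inertia. Let $X$ be a DM stack and $X\to S$ a separated morphism of finite type. Then there exist a DM stack $\oX$ proper over $S$ and a dense open immersion $X\to\oX$ over $S$.
\end{theor}

\begin{cor}\label{modelcor}
Let $R$ be a Pr\"ufer domain with fraction field $K$, for example a Dedekind domain or a valuation ring. Then any proper DM stack over $K$ is the generic fiber of a proper flat DM stack over $R$.
\end{cor}
\begin{proof}
Spread the stack out to a proper DM stack over some $R[1/a]$, and compactify the result over $R$. The schematic closure of the original stack has no $R$-torsion, so it is flat.
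\end{proof}

\subsubsection{\'Etalification}
The second result is an analog of the flattening theorem of \cite{RG}, with flatness replaced by \'etaleness.

\begin{theor}\label{etalificationth}
Let $T\to S$ be a separated morphism of finite presentation between algebraic spaces, and assume that it is \'etale over a quasi-compact open $S_0\subseteq S$. Then there exist a DM stack $S'$, a proper morphism $S'\to S$, and a finite morphism $T'\to T\times_SS'$, such that both morphisms are isomorphisms over $S_0$ and $T'\to S'$ is \'etale.
\end{theor}

\begin{rem}
(i) The stacks $\oX$ and $S'$ depend on many choices, and nothing is claimed about their singularities.

(ii) Base stacks whose inertia is not finite are not treated here.
\end{rem}

\subsection{Proofs}

\subsubsection{Pairs}
The two theorems are proved together. Let $T\to S$ be a separated morphism of finite type between noetherian algebraic spaces. A {\em pair} over $T\to S$ consists of a DM stack $X$, separated and of finite type over $S$, and a finite morphism $Z\to X\times_ST$ such that $Z\to X$ is \'etale. A {\em compactification} of $(X,Z)$ is a pair $(\oX,\oZ)$ such that $\oX$ is proper over $S$, $X$ is open in $\oX$, and $Z=\oZ\times_\oX X$. Passing to the schematic closure, we can always make $X$ dense in $\oX$.

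\subsubsection{The basic case}
We first work under the assumption of Section~\ref{uniformsec}.

\begin{prop}\label{basicprop}
Let $P$, $D$ and $U$ satisfy (\ref{chareq}), and let $(X,Z)$ be a pair over $T\to P$ such that $X\to P$ identifies $U$ with the coarse space of $X$. Then $(X,Z)$ has a compactification.
\end{prop}
\begin{proof}
Step 1. {\em There is a model $Y$ with an \'etale surjection $Y_U\to X$ over $U$, such that $Y\la x\ra\ne\emptyset$ for all $x$.} Let $U_1$ and $W$ be as in \S\ref{coarsesec}. By \S\ref{enoughsec} and \S\ref{factsec}(i), there is a model $Y_0$ with an \'etale morphism $Y_{0,U}\to U_1$ such that all sets $Y_0\la x\ra$ are non-empty. Adding $U_1$ to $Y_0$ as a component, we make this morphism surjective. Extend the finite surjection $W\times_{U_1}Y_{0,U}\to Y_{0,U}$ to a finite morphism $Y\to Y_0$. Then the maps $Y\la x\ra\to Y_0\la x\ra$ are surjective, so $Y$ is as required.

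The spaces $Y_U\times_XY_U$ and $Y_U\times_XZ$ are finite over $Y_U\times_UY_U$ and $Y_U\times_PT$, respectively. Extend them to finite morphisms $Y_1\to Y\times_PY$ and $Y_Z\to Y\times_PT$. The two projections $Y_1\to Y$ and the projection $Y_Z\to Y$ are morphisms of models, \'etale over $U$.

Step 2. {\em We may assume that these three projections are potentially \'etale.} Apply Corollary~\ref{killcor} to $Y_1\sqcup Y_1\sqcup Y_Z\to Y$. Add $U$ as a component to the resulting uniform covering $E$, so that $E_U\to U$ is surjective. Replace $Y$, $Y_1$ and $Y_Z$ by
$$Y\times_PE,\qquad Y_1\times_PE\times_PE,\qquad Y_Z\times_PE .$$
The properties from Step 1 are preserved. All elements of $E\la x\ra$ have the same stabilizer, so forgetting one of the two factors $E$ does not change stabilizers. Hence the three new projections preserve inertia, and Proposition~\ref{inertiaprop} applies.

Step 3. {\em Construction of a stack.} Choose $P'$ so that both projections $Y'_1\to Y'$ and the projection $Y'_Z\to Y'$ are \'etale. The spaces $Y'$, $Y'_1$ and $Y'_1\times_{Y'}Y'_1$ are $U$-normal, and $Y'_1$ is integral over $Y'\times_{P'}Y'$. By \S\ref{normalsec}, the identity, the inversion and the composition of the groupoid $Y_U\times_XY_U\rightrightarrows Y_U$ extend to $Y'_1\rightrightarrows Y'$. The groupoid axioms hold because they hold over $U$.

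The quotient $\calX=[Y'/Y'_1]$ is a DM stack over $P'$, and $\calX_U=X$ is dense in it. The morphism $Y'_1\to Y'\times_{P'}Y'$ is integral and of finite type, hence finite. So $\calX$ is separated over $P$.

Let $\calZ$ be the integral closure of $\calX\times_PT$ in $Z$. Its pullback to $Y'$ is $Y'_Z$, so $\calZ\to\calX$ is \'etale and of finite presentation. Therefore the integral morphism $\calZ\to\calX\times_PT$ is finite and of finite presentation.

Step 4. {\em Descent to finite type.} By \S\ref{approxsec}, $\calX$ is a limit of DM stacks $\calX_\lambda$, separated and of finite type over $P$, with affine transition morphisms. Replace each $\calX_\lambda$ by the schematic image of $\calX$. Since $X$ is of finite type over $U$, the morphism $X\to(\calX_\lambda)_U$ is then an isomorphism for large $\lambda$. Increasing $\lambda$, we can descend $\calZ$ to a finite morphism $\oZ\to\calX_\lambda\times_PT$ with $\oZ\to\calX_\lambda$ \'etale. Set $\oX=\calX_\lambda$. Then $(\oX,\oZ)$ is a pair which restricts to $(X,Z)$ over $U$, and $X$ is dense in $\oX$.

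Step 5. {\em The stack $\oX$ is proper over $P$.} Let $C$ be its coarse space, and embed $C$ as a dense open in a proper $P$-space $\overline C$. Since $C_U=U$ is dense and closed in $\overline C_U$, we have $\overline C_U=U$. By \S\ref{centersec}, any point $c\in\overline C$ over $D$ is the center of a $P$-morphism $\Spec(O)\to\overline C$ for some boundary point $x$. An element of $Y\la x\ra$ gives a $P$-morphism $\Spec(O)\to Y'\to\oX\to C$. The two morphisms agree at the generic point, so they coincide. Thus $c\in C$. Hence $C=\overline C$, and $\oX$ is proper.
\end{proof}

\subsubsection{Bases of finite type over $\bfZ$}
The general case requires two applications of the basic one, first over $\bfQ$ and then over finitely many primes.

\begin{prop}\label{pairprop}
If $S$ is of finite type over $\bfZ$ then any pair $(X,Z)$ over $T\to S$ has a compactification.
\end{prop}
\begin{proof}
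Compactify the coarse space of $X_\bfQ$ over $S_\bfQ$ and blow up the boundary. This gives a $\bfQ$-space $P$. Applying Proposition~\ref{basicprop} to $T\times_SP\to P$, we obtain a compactification of $(X_\bfQ,Z_\bfQ)$ over $S_\bfQ$. It spreads out to a compactification $(X_m,Z_m)$ of $(X[1/m],Z[1/m])$ over $S[1/m]$ for some $m\ge1$.

Glue $(X,Z)$ and $(X_m,Z_m)$ along $X[1/m]$, and denote the result by $(X^+,Z^+)$. The stack $X^+$ is separated over $S$, because $X^+\times_SX^+$ is covered by $X\times_SX$ and $X_m\times_SX_m$. So $(X^+,Z^+)$ is a pair, and $X^+[1/m]=X_m$ is proper over $S[1/m]$.

Now compactify the coarse space of $X^+$ over $S$ and blow up the boundary. The boundary is empty over $S[1/m]$, so a power of $m$ vanishes on it. Proposition~\ref{basicprop} gives a compactification of $(X^+,Z^+)$, which is also one of $(X,Z)$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{nagatath}}
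By \S\ref{approxsec}, $X$ is a closed substack of a DM stack which is separated and finitely presented over $S$. The latter descends to a DM stack with finite inertia and of finite type over $\bfZ$ that approximates $S$. Given a compactification of the descended stack, we pull it back to $S$ and take the schematic closure of $X$. So we may assume that $S$ is of finite type over $\bfZ$.

Let $S_c$ be the coarse space of $S$. By Proposition~\ref{pairprop} with $T=Z=\emptyset$, the stack $X$ is open in a DM stack $X_1$ proper over $S_c$. The morphism $X\to X_1\times_{S_c}S$ is representable, separated and quasi-finite, and its target is proper over $S$. Apply \S\ref{blowsec}(iii) to it and take the closure of $X$.\qed

\subsubsection{Proof of Theorem~\ref{etalificationth}}
The conclusion is stable under base change, so by \S\ref{approxsec} we may assume that $S$ is of finite type over $\bfZ$. Let $(S',T')$ be a compactification of the pair $(S_0,T\times_SS_0)$ in which $S_0$ is dense. The open immersion $S_0\to S'\times_SS_0$ is a section of a separated morphism, so it is proper. Its image is dense, and hence it is an isomorphism. The remaining assertions hold by the definition of a compactification.\qed

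\end{document}
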